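\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ha}{\mathcal H}
\newcommand{\A}{\mathcal S}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The sharp interface limit of the Allen--Cahn action functional in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49J45; Secondary 35R60, 60F10, 53E10}
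\keywords{Allen--Cahn equation, action functional, Gamma-convergence, immersed curves}

\begin{abstract}
The Allen--Cahn action measures the cost of rare events for a stochastically perturbed phase field. Mugnai and R\"oger bounded its sharp interface limit from below by a functional on evolving measures. On the two-dimensional torus we prove the matching upper bound for all evolutions of immersed curves with bounded density ratios. The curves need not move smoothly, and they may cross, carry multiplicity, nucleate and vanish. For the cosine potential only immersed curves have finite action, so that the Gamma-limit is identified at every evolution with bounded density ratios. It differs from the expected limit, the relaxation over embedded interfaces.
\end{abstract}
\maketitle

\section{Introduction}
We are concerned with the limit $\eps\to0$ of the \emph{Allen--Cahn action functional}
\begin{gather}
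 \A_\eps(u):=\int_0^T\!\!\int\Big(\sqrt\eps\,\partial_tu+\frac1{\sqrt\eps}\big(-\eps\Delta u+\frac1\eps W'(u)\big)\Big)^2dx\,dt,
\end{gather}
where $W$ is a double-well potential with wells at $\pm1$. Kohn, Otto, Reznikoff and Vanden-Eijnden \cite{KORV} proposed to describe this limit by the \emph{reduced action}
\begin{gather}\label{eq:red}
 \A^0(u):=c_0\int_0^T\!\!\int_{\Sigma_t}|v-H|^2\,d\Ha^{n-1}dt+8c_0\sum_i\Ha^{n-1}(\Sigma_i).
\end{gather}
Here the phase boundary $\Sigma_t$ moves smoothly with velocity $v$ and mean curvature $H$, except when a double interface nucleates along some $\Sigma_i$ or is annihilated. The constant $c_0$ is the surface tension. The following is known.
\begin{itemize}
\item In one dimension the limit is understood \cite{KRT,WT}.
\item In higher dimensions recovery sequences were constructed formally for piecewise smooth evolutions \cite{KORV}.
\item For $n=2,3$ Mugnai and R\"oger \cite{MR} proved a lower bound for arbitrary sequences. It is a functional of the limit $\mu$ of the energy measures, and it accounts for multiplicities and hidden boundaries.
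\end{itemize}
The lower bound lives on very rough evolutions, called $L^2$-flows, and the upper bound on smooth ones. In \cite{MR} Gamma-convergence is therefore obtained under two hypotheses: that recovery sequences exist for piecewise smooth evolutions, and that these approximate all limit evolutions in action. The resulting limit is the $L^1$-relaxation $\overline\A$ of $\A^0$.

We treat this problem for $n=2$ with periodic boundary conditions. Our main result shows that the lower bound is attained at every $L^2$-flow which consists of closed immersed curves at almost every time and satisfies $\mu^t(B_\rho)\le N\rho$ for some $N$. This holds for the quartic potential of \cite{MR} and for the cosine potential. For the latter we show that no other evolutions occur in the limit. We thus obtain the Gamma-limit at every evolution with bounded density ratios. As consequences we characterize the Brakke flows that are limits with vanishing action, and we show that $\overline\A$ is not the Gamma-limit. We have not been able to remove the density bound; see Section \ref{sec:concl}.

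The main difficulty is that an $L^2$-flow has no parametrization. Its curves may exchange their continuations wherever they touch, and they may appear and disappear at a dense set of times. We therefore keep only finitely many time slices and build a new evolution between them. Each slice is first transported by a smooth approximation of the velocity, which produces the integral term in \eqref{eq:red}. The remaining error is corrected in a short time. The continuity equation for $\mu$ lets us pair the curves of two consecutive slices locally. Curves without a partner are supplied by thin ovals that run backwards through curve shortening flow, and these give exactly the nucleation cost.

\subsection{Crossing interfaces}
The Allen--Cahn equation has entire solutions whose nodal sets are asymptotic to two crossing lines \cite{DFP,KLP}. For this reason the diffuse elastica functional does not converge to the relaxed energy of embedded curves \cite{ERR,Mu}. Our construction uses the same solutions. The cosine potential leads to the sine-Gordon equation, whose finite-index solutions were classified by Liu and Wei \cite{LW}. Chodosh and Mantoulidis \cite{CM} deduced that min-max limit interfaces on surfaces are immersed geodesics. We need a version of this for functions that solve the equation only up to an error in $L^2$. We derive it from the classical higher conservation laws \cite{WSK}, which show that the limit is a curvature varifold in the sense of \cite{Hu}.

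\subsection{Large deviations}
The action is the rate functional of the Allen--Cahn equation with weak noise. A lower bound for $\A_\eps$ says that certain interface motions are unlikely. Bertini, Butt\`a and Pisante \cite{BBP} turned it into a large deviations upper bound. The opposite estimate requires the density of regular evolutions in action, which is our Theorem \ref{thm:dense}. Minimizers of the reduced action were studied in \cite{MaR}.

\subsection{Organization}
Sections \ref{sec:not} and \ref{sec:flows} contain the notation and the limit functional, and Section \ref{sec:results} the results. The approximation of rough evolutions occupies Sections \ref{sec:two} and \ref{sec:dense}. Phase fields are constructed in Section \ref{sec:rec}. The lower bound is proved in Sections \ref{sec:static} and \ref{sec:main}. Section \ref{sec:concl} compares our limit with $\overline\A$, and the Appendix records the conservation laws.

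\section{Notation and Assumptions}\label{sec:not}
Let $\T=\R^2/\Z^2$ and $\T_T=[0,T]\times\T$. The potential $W$ is one of
\begin{gather*}
 W_4(s)=\tfrac14(1-s^2)^2,\qquad
 W_{\cos}(s)=\begin{cases}\pi^{-2}(1+\cos\pi s),&|s|\le1,\\ \frac12(|s|-1)^2,&|s|>1.\end{cases}
\end{gather*}
We put $c_0=\int_{-1}^1\sqrt{2W}$ and let $q$ solve $q'=\sqrt{2W(q)}$, $q(0)=0$. Phase fields are smooth in space, and continuous and piecewise smooth in time. To a phase field $u_\eps$ we associate
\begin{gather*}
 w_\eps=-\eps\Delta u_\eps+\frac1\eps W'(u_\eps),\qquad
 \mu_\eps^t=\frac1{c_0}\Big(\frac\eps2|\nabla u_\eps|^2+\frac1\eps W(u_\eps)\Big)(t,\cdot)\,dx,\\
 \D_\eps(u_\eps)=\frac1{c_0}\int_{\T_T}\eps(\partial_tu_\eps)^2+\frac1\eps w_\eps^2\,dx\,dt .
\end{gather*}
Since $\frac d{dt}\mu_\eps^t(\T)=c_0^{-1}\int w_\eps\partial_tu_\eps\,dx$, we have
\begin{gather}\label{eq:sym}
 \A_\eps=c_0\big(\D_\eps+2\mu^T_\eps(\T)-2\mu_\eps^0(\T)\big),\qquad
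 \mu_\eps^t(\T)\le\mu_\eps^0(\T)+\tfrac12\D_\eps .
\end{gather}
An \emph{evolution} $(u,\mu)$ is a measurable family of functions $u(t)$ and finite measures $\mu^t$ on $\T$, $t\in[0,T]$. We also write $\mu=dt\otimes\mu^t$. By $u_\eps\to(u,\mu)$ we mean that $u_\eps\to u$ in $L^1(\T_T)$ and $dt\otimes\mu^t_\eps\to\mu$ weakly, and that $u_\eps(t)\to u(t)$ in $L^1(\T)$ and $\mu_\eps^t\to\mu^t$ for $t=0,T$. An evolution has \emph{bounded density ratios} if for some $N$
\begin{gather}\label{eq:density}
 \mu^t(B_\rho(x))\le N\rho\qquad\text{for almost all }t\text{ and all }x,\rho .
\end{gather}

\section{Flows of immersed curves}\label{sec:flows}
A \emph{system} $\Gamma$ is a finite, possibly empty, family of closed immersed $W^{2,2}$ curves, as in \cite{BDP} but with crossings allowed. Let $\mu_\Gamma$ be its length measure with multiplicity, $H$ its curvature vector, and $\B(\Gamma)=\int|H|^2d\mu_\Gamma$. Two such curves have the same curvature almost everywhere on their intersection, so $H$ and $\B$ depend only on $\mu_\Gamma$. For a single closed curve the sum of length and $\B$ is bounded below by a positive constant.

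We call $(u,\Gamma)$, or $(u,\mu_\Gamma)$, a \emph{state} if $u\in BV(\T;\{-1,1\})$ and $\Gamma$ bounds $\{u=1\}$ modulo two. This means that $\partial^*\{u=1\}$ is, up to a null set, the set where $\Gamma$ has odd multiplicity.

\begin{definition}\label{def:flow}
An evolution $(u,\mu)$ is an \emph{immersed flow} if the following holds.
\begin{enumerate}[(a)]
\item $(u(t),\mu^t)$ is a state for $t=0,T$ and for almost all $t$. The masses $\mu^t(\T)$ are essentially bounded, and $H\in L^2(\mu)$.
\item $u\in C([0,T];L^1(\T))$ and $|\partial_tu|\le g\mu$ for some $g\in L^2(\mu)$.
\item There are $v\in L^2(\mu;\R^2)$ and a finite signed measure $\omega$ on $\T_T$ such that for all $\phi\in C^1(\T_T)$
\begin{gather}\label{eq:cont}
 \mu^T(\phi(T))-\mu^0(\phi(0))=\int(\partial_t\phi+v\cdot\nabla\phi)\,d\mu+\int\phi\,d\omega .
\end{gather}
\end{enumerate}
With $\omega^s$ the part of $\omega$ that is singular with respect to $\mu$, we set
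\begin{gather*}
 \D(u,\mu)=\inf_{(v,\omega)}\Big\{\int|v|^2+|H|^2\,d\mu+2|\omega^s|(\T_T)\Big\},\\
 \A(u,\mu)=c_0\big(\D(u,\mu)+2\mu^T(\T)-2\mu^0(\T)\big).
\end{gather*}
For all other evolutions we set $\A(u,\mu)=\infty$.
\end{definition}

Condition (c) is the $L^2$-flow property of \cite{MR}. The use of the full singular part follows \cite{BBP}. We approximate immersed flows by the following simpler objects.

\begin{definition}\label{def:path}
A \emph{path} is a family of states $(u(t),\Gamma_t)$ with $u$ continuous in $L^1$, such that between finitely many exceptional times $\Gamma_t$ is parametrized by a $C^1$ family $\gamma(t)$ of $W^{2,2}$ immersions. At an exceptional time each curve either extends as such a family, or is born or dies at a point, with the product of its length and $\B$ bounded. The system may also be \emph{reconnected} at such a time, that is, cut at finitely many points and glued to another system. The \emph{cost} of the path is $\iint|\partial_t\gamma^\perp|^2+|H|^2\,d\mu_{\Gamma_t}dt$, and is required to be finite.
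\end{definition}

Reversing time does not change the cost. Along a path the length changes by at most half the cost.

\section{Convergence of the action functional}\label{sec:results}
We state the results here and give the proofs in Sections \ref{sec:two}--\ref{sec:main}.

\subsection{The Gamma-limit}
\begin{theorem}\label{thm:main}
Let $(u,\mu)$ be an evolution whose values at $t=0$ and $t=T$ are states.
\begin{enumerate}[(i)]
\item Let $W=W_{\cos}$, or let $W=W_4$ and $(u(t),\mu^t)$ be a state for almost all $t$. Then $u_\eps\to(u,\mu)$ implies $\liminf_{\eps\to0}\A_\eps(u_\eps)\ge\A(u,\mu)$.
\item Let $W$ be either potential, and let $(u,\mu)$ be an immersed flow with bounded density ratios. Then there are $u_\eps\to(u,\mu)$ with $\A_\eps(u_\eps)\to\A(u,\mu)$. If the system at $t=0$ or $t=T$ is empty, then $u_\eps(t)=u(t)$ at that time. The infimum in Definition \ref{def:flow} is attained by a pair $(v,\omega)$ with
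\begin{gather}\label{eq:formula}
 \A(u,\mu)=c_0\int|v-H|^2\,d\mu+4c_0\,(\omega^s)^+(\T_T).
\end{gather}
\end{enumerate}
In particular, for $W=W_{\cos}$ the Gamma-limit of $\A_\eps$ exists and equals $\A$ at every such evolution with bounded density ratios.
\end{theorem}

The theorem includes the switching problem $u_\eps(0)=-1$, $u_\eps(T)=1$. For piecewise smooth evolutions the last term in \eqref{eq:formula} is the nucleation cost of \cite{KORV,MR}. For evolutions without cost the density bound is automatic.

\begin{corollary}\label{cor:brakke}
Let $\mu$ be a Brakke flow, so that \eqref{eq:cont} holds with $v=H$ and $\omega\le-|H|^2\mu$. Let $u$ satisfy Definition \ref{def:flow}(b), and let the values of $(u,\mu)$ at $t=0,T$ be states. For $W=W_{\cos}$ there are $u_\eps\to(u,\mu)$ with $\A_\eps(u_\eps)\to0$ if and only if $(u(t),\mu^t)$ is a state for almost all $t$. For $W=W_4$ this condition is sufficient.
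\end{corollary}

\subsection{Approximation by paths}
The central result does not involve phase fields.

\begin{theorem}\label{thm:dense}
Let $(u,\mu)$ be an immersed flow with bounded density ratios. There are paths $(u_j,\Gamma_j)$ on $[0,T]$, with the same end states as $(u,\mu)$, such that $u_j\to u$ in $L^1(\T_T)$, $dt\otimes\mu_{\Gamma_{j,t}}\to\mu$, and the upper limit of their costs is at most $\D(u,\mu)$.
\end{theorem}

It rests on an estimate for two states. We formulate it at unit scale on a large torus, and write $B_z=B_{100}(z)$ for $z\in\Z^2$.

\begin{proposition}\label{prop:two}
For $N,\delta>0$ there are $M\in\mathbb N$ and $\eta,C>0$ with the following property. Let the side of the torus be a large multiple of $M$. Let $(u,\Gamma)$, $(u',\Gamma')$ be states with density ratios at most $N$, and let $\mu_{\Gamma'}-\mu_\Gamma=\omega-\dive J$ with measures $\omega,J$. Put
\begin{gather*}
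 Z=\{x:|\omega|(B_C(x))>\tfrac14\},\qquad a_z=|B_z\cap\{u\ne u'\}| .
\end{gather*}
Then the states are joined by a path of duration at most $C$ and cost at most
\begin{gather}\label{eq:two}
 (2+\delta)|\omega|(Z)+C\Big(\B(\Gamma)+\B(\Gamma')+\sum_z|J|(B_z)^2+\#\{z:a_z>\eta\}\Big).
\end{gather}
\end{proposition}

\subsection{Passage between phase fields and curves}
\begin{proposition}\label{prop:rec}
For every path on $[0,T]$ there are phase fields $u_\eps$ converging to it such that $\limsup\D_\eps(u_\eps)$ is at most its cost. At an end with empty system $u_\eps$ equals the prescribed constant.
\end{proposition}

The lower bound uses the following statement at fixed times.

\begin{proposition}\label{prop:static}
Let $u_\eps\in C^\infty(\T)$ satisfy $\mu_\eps(\T)+\int w_\eps^2/\eps\le C$, and let $u_\eps\to u$ in $L^1$ and $\mu_\eps\to\mu$. Then $\int|\frac\eps2|\nabla u_\eps|^2-\frac1\eps W(u_\eps)|\to0$. If $W=W_{\cos}$, then $(u,\mu)$ is a state. Whenever $(u,\mu)$ is a state, $c_0^{-1}w_\eps\nabla u_\eps\to H\mu$ weakly.
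\end{proposition}

For $W_4$ this is due to R\"oger and Sch\"atzle \cite[Theorem 4.1, Propositions 4.9, 4.10]{RS}.

\section{Proof of Proposition \ref{prop:two}}\label{sec:two}
In this section \emph{joined at cost $a$} means joined by a path of bounded duration and cost at most $a$. Operations on different parts of a system are carried out simultaneously, even if these parts overlap in the plane. The curves at rest then cost their energy $\B$ per unit time.

\subsection{Replacing a part of a system}
A \emph{tangle} $A$ is a finite family of $W^{2,2}$ arcs and closed curves. Its \emph{boundary} is the collection of its endpoints together with their outward tangents. We write $\|A\|$ for the sum of its length, its energy $\B$, and the number of its arcs. The next lemma is a variant of the deformation theorem of Federer and Fleming.

\begin{lemma}\label{lem:replace}
Suppose that, after cutting at finitely many points, $\Gamma$ consists of tangles $K$ and $A$, and $\Gamma'$ of $K$ and $A'$. Then the states $(u,\Gamma)$ and $(u',\Gamma')$ are joined at cost
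$C\big(\|A\|+\|A'\|+|\{u\ne u'\}|+\B(K)\big)$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
A closed curve $\gamma$ in a ball of fixed radius is created at cost $C\|\gamma\|$ by dilating it with the factor $t^{2/3}$, $0<t\le1$. It can be deleted at the same cost.

Assume first that $A$ and $A'$ lie in such a ball and that $u=u'$ outside it. The two tangles have the same boundary. Pair its elements arbitrarily and connect each pair by an arc of bounded length and energy. This gives a tangle $A^*$ that closes up both $A$ and $A'$. Create the system $A'\cup A^*$, reconnect, and delete $A\cup A^*$. This \emph{local exchange} proves the lemma in this case.

In general cut $A$ and $A'$ into $n\le C(\|A\|+\|A'\|)$ pieces of length at most one, and assign to each cut point a nearest lattice point. By local exchanges replace each piece by an arc that follows a short lattice path between the points assigned to its ends. We choose this arc to consist of the middle thirds of the lattice edges and of bounded connecting arcs, each assigned to one lattice point. If both ends are assigned to the same point, we leave the piece unchanged and assign it to that point. Now $A$ consists of middle thirds and of tangles $A_z$ near the lattice points $z$, and likewise $A'$.

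Let $\hat u$ be the present phase of the first system, flipped on the cones (modulo two) over all $A_z$ with vertex $z$. Define $\hat u'$ in the same way. The boundary of $F=\{\hat u\ne\hat u'\}$ consists of the edges whose middle thirds have multiplicities of different parity in the two tangles. Hence $F$ is a union of lattice squares, and their number is at most $|\{u\ne u'\}|+Cn$.

For each square of $F$ create in the first system a rounded square that contains the four middle thirds. After this $\hat u=\hat u'$, and all multiplicities agree modulo two. Next exchange each surplus pair of middle thirds, in either system, for two small loops, one at each end, and add these loops to the adjacent $A_z$ or $A'_z$. Now $A_z$ and $A_z'$ have the same boundary, and we exchange one for the other. The last two operations do not change $\hat u$ and $\hat u'$, so the states coincide. Each of the four rounds costs at most the stated amount.
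\end{proof}

\subsection{Pairing nearby curves}
Let $d_z\in[0,\infty]$ be the least number such that
\begin{gather}\label{eq:dz}
 |\mu_\Gamma(\phi)-\mu_{\Gamma'}(\phi)|\le\tfrac14\|\phi\|_\infty+d_z\|\nabla\phi\|_\infty\qquad\text{for all }\phi\in C^1_c(B_z).
\end{gather}
The first term on the right cannot hide a whole curve. For this reason small changes of mass will cost nothing.

\begin{lemma}\label{lem:crude}
Let $(\mu_\Gamma+\mu_{\Gamma'})(B_z)\le N$ for all $z$. There are $\eta_0,C>0$, depending only on $N$, such that the two states are joined at cost
\begin{gather}\label{eq:crude}
 C\Big(\B(\Gamma)+\B(\Gamma')+\sum_z\min\{1,d_z^2\}+\#\{z:a_z>\eta_0\}\Big).
\end{gather}
\end{lemma}
\begin{proof}
Put $e_z=d_z+(\int_{B_z}|H|^2d\mu_\Gamma+\int_{B_z}|H|^2d\mu_{\Gamma'})^{1/2}$. Call $z$ \emph{good} if $e_z,a_z\le\eta_0$, and \emph{bad} otherwise. Let $n$ be the number of bad points. Both $n$ and $\sum_{z\text{ good}}e_z^2$ are bounded by \eqref{eq:crude}.

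\emph{Step 1: Local pairing.} Let $z$ be good. A \emph{strand} is a maximal subarc in $B_z$, of either system, that meets $B_{50}(z)$. Its tangent turns by at most $\sqrt N e_z$. So it is within $Ce_z$ of a line in $C^1$, and there are at most $N$ strands. We claim that a family of strands of $\Gamma$ can be paired bijectively with a family of strands of $\Gamma'$, such that the families contain all strands meeting $B_{39}(z)$, and partners are within $C_1e_z$ of each other in $C^1$.

Measure the distance of two lines by the Hausdorff distance of their parts in $B_z$. Fix a large $L=L(N)$. There is $\Lambda=L^je_z$ with $1\le j\le N^2+1$ such that no distance between two of our lines lies in $(\Lambda,L\Lambda]$. (If $e_z=0$, take any small $\Lambda$ with this property.) Having distance at most $\Lambda$ is then an equivalence relation. For small $\eta_0$ we have $L\Lambda\le1$.

Consider a class with a line that meets $B_{40}(z)$. Choose coordinates in which this line is the $x_1$-axis and the origin lies in $B_{40}(z)$. Insert $\phi=\phi_1(x_1)\phi_2(x_2/C\Lambda)$ into \eqref{eq:dz}, where $0\le\phi_i\le1$ are supported in $[-2,2]$, $\int\phi_1=1$, and $\phi_2=1$ on $[-1,1]$. Each strand of the class contributes $1+O(\Lambda)$. Any other strand stays in the support of $\phi$ for a length $O(1/L)$. The right-hand side is at most $\frac14+C/L$. So the class contains equally many strands of $\Gamma$ and $\Gamma'$, and the claim follows.

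\emph{Step 2: Knots.} The pairings at neighbouring lattice points need not agree, and we now make this harmless. Divide all curves of both systems that have length at least one into arcs of length between $\frac12$ and $1$. On each arc whose distance from the bad points exceeds $200$ choose a point $p$. These arcs are almost straight and have bounded overlap. Choosing the points one after another, we can keep them at mutual distance at least $4c$, with $c=c(N)>0$. We take $\eta_0\ll c$ and put $e(p)=\max\{e_z:|z-p|\le20\}$.

The \emph{knot} at $p$ is the smallest set of strands of the two systems that contains the strand on which $p$ was chosen, and contains every strand within $C_1e(p)$ of one of its members in $C^1$ near $p$. All members are graphs $f$ over the tangent line at $p$, with $|f|+|f'|\le Ce(p)$. The point over $p$ on a member is called a \emph{node}. By construction, the pairing at any $z$ with $|z-p|\le20$ preserves membership in the knot at $p$.

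A \emph{link} is an arc of a strand between two consecutive nodes that belong to points $p,p'$ with $|p-p'|\le3$. For each such pair fix a lattice point near $p$. Its pairing preserves all nearby knots, and also the order of the nodes along a strand. It therefore gives a bijection between the links of $\Gamma$ and the links of $\Gamma'$ from $p$ to $p'$.

\emph{Step 3: Motion.} In both systems deform each member $f$ of the knot at $p$ linearly to $(1-\chi)f$, where $\chi$ is supported in $[-c,c]$ and equals one on $[-c/2,c/2]$. The supports belonging to different $p$ are disjoint, and the cost is $Ce(p)^2$ for each knot. Paired links now coincide near both ends. They are graphs over the segment $pp'$, their distance is at most $C(e(p)+e(p'))$, and so is the $L^2$ norm of their second derivatives. Move each link of the first system linearly to its partner. Together with the curves at rest, this step costs at most $C(\B(\Gamma)+\B(\Gamma')+\sum_{z\text{ good}}e_z^2)$.

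The two systems now have the same links. Every point of a curve at distance more than $210$ from the bad points lies on a link. The remaining arcs between nodes have length at least one. So the remaining tangles satisfy $\|A\|+\|A'\|\le C(n+\B(\Gamma)+\B(\Gamma')+\sum_{z\text{ good}}e_z^2)$.

If $z$ has distance more than $400$ from the bad points, the present phases are either equal or opposite throughout $B_z$. They differ there on an area of at most $C\eta_0$, so they are equal. Hence they differ on a total area of at most $Cn$, and Lemma \ref{lem:replace} completes the path.
\end{proof}

\subsection{The cost of nucleation}
The curves $\{\cos x_2=e^t\cosh x_1,\ |x_2|<\pi/2\}$, $t<0$, form an ancient solution of curve shortening flow that contracts to a round point \cite{An}. Rescale them by a small factor $h$. For a segment of length $\ell\ge1$ we obtain a convex oval with the same endpoints and width less than $\pi h$, which we call a \emph{clip}. It has length at most $2\ell+2\pi h$ and energy $\B\le C/h$. At distance at least one from its ends it consists of two graphs within $Ch$ of the segment in $C^1$. Reversing the flow creates the clip in time at most $\ell$. Since $\partial_t\gamma=-H$, the cost is twice the final length, hence at most $4\ell+4\pi h$.

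\begin{proof}[Proof of Proposition \ref{prop:two}]
We choose $h$ small, then $M$ large, then $\eta_1$ small. The constants $C_N$ depend on none of these, and $o(1)$ tends to zero with $\eta_1$.

Tile the torus by open squares $Q$ of side $M$, and let $Q^*$ be the concentric ball of radius $5M$. Let $S$ be the open $2\sqrt M$-neighbourhood of the grid. Averaging over lattice translations of the grid, we arrange that
\begin{gather}\label{eq:strip}
 |\omega|(Z\cap S)\le CM^{-1/2}|\omega|(Z).
\end{gather}
Call $Q$ \emph{heavy} if $|\omega|(B_z)>\frac14$ for some $z\in\overline Q$. Taking $C\ge10M$ in the definition of $Z$, we have $Q\subset Z$ for heavy $Q$, and there are at most $C_N|\omega|(Z)$ heavy squares. Call $Q$ \emph{flat} if on $Q^*$ the bending energies, the mass of $J$ and the area of $\{u\ne u'\}$ are all at most $\eta_1$. For $\eta$ small, the number of squares that are not flat is bounded by the second term in \eqref{eq:two}.

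Let $Q$ be heavy and flat. If $\eta_1\to0$, the strands of the two systems converge, along subsequences, in $C^1$ to at most $C_N$ lines $L_l$ with multiplicities $n_l$ and $n'_l$. The phases have the same limit, so $n_l\equiv n'_l$ modulo two. The measure $\sum(n'_l-n_l)\Ha^1\llcorner L_l$ is the distributional limit of $\omega$. By compactness and lower semicontinuity we therefore find, for small $\eta_1$, lines and multiplicities such that the strands near $Q$ are within $o(1)$ of the lines, the parities agree, and
\begin{gather}\label{eq:lines}
 m(O):=\sum_l|n_l-n'_l|\,\Ha^1(L_l\cap O)\le|\omega|(O)+o(1)\quad\text{for }O=Q,\ Q\cap S .
\end{gather}
Along each chord $L_l\cap Q$ of length at least $\sqrt M$ we add $|n_l-n_l'|/2$ clips to the system with the smaller multiplicity. We time all clips to be completed at the same moment. Creating them costs at most $(2+Ch)\,m(Q)$ for each square, and $CM(\B(\Gamma)+\B(\Gamma'))$ in total for the curves at rest.

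We apply Lemma \ref{lem:crude} to the enlarged systems. Their mass in each $B_z$ is at most $C_N$, so the constants of the lemma depend only on $N$. The clips in $Q$ add at most $C_Nh^{-1}M^{-1/2}m(Q)$ to $\B$. They increase $a_z$ by at most $C_Nh<\eta_0/2$, so the last term in \eqref{eq:crude} is controlled by \eqref{eq:two}. To estimate $\sum\min\{1,d_z^2\}$ we distinguish four cases, which cover all $z$.
\begin{itemize}
\item $B_z$ meets no clip and $|\omega|(B_z)\le\frac14$. Then $d_z\le|J|(B_z)$.
\item $z$ lies in a square that is not flat. There are at most $CM^2$ such points for each of these squares.
\item $z$ is within $\sqrt M$ of the grid, and $B_z$ meets a clip or $|\omega|(B_z)>\frac14$. The number of these points is at most $C_N(|\omega|(Z\cap S)+\sum_Qm(Q\cap S))$.
\item $z$ lies in a heavy flat square $Q$, farther than $\sqrt M$ from the grid. Then every line through $B_z$ has a chord of length at least $\sqrt M$, so the multiplicities have been equalized. Thus $d_z=o(1)$ if $B_z$ meets no clip, and $d_z\le C_Nh$ for the at most $C_Nm(Q)$ other points.
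\end{itemize}
By \eqref{eq:strip} and \eqref{eq:lines} the total cost is at most
\begin{gather*}
 \big(2+C_Nh+C_Nh^{-1}M^{-1/2}+o(1)\big)|\omega|(Z)
\end{gather*}
plus the second term in \eqref{eq:two}.
\end{proof}

\section{Proof of Theorem \ref{thm:dense}}\label{sec:dense}
Fix a pair $(v,\omega)$ satisfying \eqref{eq:cont}. Extend the evolution by its end states to $t<0$ and $t>T$, with $v=g=0$ there. After enlarging $N$, \eqref{eq:density} still holds. Fix $\delta>0$, then a small $\theta>0$, and then a smooth field $X$ with compact support in $(0,T)\times\T$ and $\int|v-X|^2d\mu\le\theta^2$. Let $\Phi_{s,t}$ be its flow. The constants $C$ below depend on $N$ and $\delta$ only, whereas the symbols $O(\cdot)$ and $o(1)$ refer to the limit $\tau\to0$ of the time step.

Put $r=\sqrt{\theta\tau}$, and choose $\tau$ such that $1/r$ is a multiple of the number $M$ from Proposition \ref{prop:two}, applied with $2N$. Let $t_k=t_0+k\tau$, $k=0,\dots,K$, run from $t_0\in(-\tau,0)$ to the first value beyond $T$. Averaging over $t_0$, we may assume that all $t_k$ are times at which the evolution is a state $(u(t_k),\Gamma_k)$, \eqref{eq:density} holds, and \eqref{eq:cont} can be localized, and that
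\begin{gather}\label{eq:riemann}
 \tau\sum_k\int|X|^2+|H|^2\,d\mu^{t_k}\le\int_{\T_T}|X|^2+|H|^2\,d\mu+o(1).
\end{gather}

\emph{Transport.} Move the $k$-th state by $\Phi_{t_k,t}$ until $t=t_{k+1}$, and call the result $(u_k^*,\Gamma_k^*)$. The maps are within $O(\tau)$ of the identity in $C^2$. So the total cost of these motions is bounded by the right-hand side of \eqref{eq:riemann}.

\emph{Correction.} Test \eqref{eq:cont} on $I_k=(t_k,t_{k+1})$ with $\phi\circ\Phi_{t,t_{k+1}}$. This gives
\begin{gather*}
 \mu_{\Gamma_{k+1}}-\mu_{\Gamma_k^*}=\omega_k-\dive J_k .
\end{gather*}
Here $\omega_k$ is the image of $\omega\llcorner(I_k\times\T)$ under $\Phi_{t,t_{k+1}}$, plus a measure bounded by $O(\tau)\mu_{\Gamma_k^*}$. Points move by $O(\tau)\ll r$. Hence for a ball $B$ of radius $100r$, Cauchy--Schwarz and \eqref{eq:density} yield
\begin{gather*}
 |J_k|(B)^2\le\Big(2\int_{I_k\times2B}|v-X|\,d\mu\Big)^2\le Cr\tau\int_{I_k\times2B}|v-X|^2d\mu .
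\end{gather*}
We join $(u_k^*,\Gamma_k^*)$ to $(u(t_{k+1}),\Gamma_{k+1})$ by Proposition \ref{prop:two}, rescaled by $r$ in space and $r^2$ in time. Resting if necessary, we give each correction the same duration $Cr^2$. Costs scale like $r$, so the sum of the costs is at most
\begin{gather}\label{eq:sum}
 (2+\delta)\sum_k|\omega_k|(Z_k)+Cr^2\sum_k\big(\B(\Gamma_k^*)+\B(\Gamma_{k+1})\big)+\frac{C\tau}{r^2}\int|v-X|^2d\mu+Crn .
\end{gather}
Here $Z_k=\{x:|\omega_k|(B_{Cr}(x))>r/4\}$, and $n$ counts the pairs $(k,z)$ for which $u_k^*$ and $u(t_{k+1})$ differ on an area larger than $\eta r^2$ in $B=B_{100r}(rz)$.

The second and third terms together are at most $C\theta(1+\int|X|^2+|H|^2d\mu)+o(1)$.

For the first term note that $\sum_k|\omega_k|(\T)=O(1)$. So the sets $Z_k$ are covered by $O(1/r)$ balls of radius $Cr$ in total. By \eqref{eq:density} the union of the corresponding doubled cylinders over $I_k$ has $\mu$-measure $O(\tau)$. The absolutely continuous part of $\omega$ therefore contributes $o(1)$. The terms $O(\tau)\mu_{\Gamma_k^*}$ contribute $O(\tau)$. Hence $\sum_k|\omega_k|(Z_k)\le|\omega^s|(\T_T)+o(1)$.

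For the last term, $u_k^*$ and $u(t_k)$ differ in $B$ on an area $O(\tau r)$. Each pair counted by $n$ thus satisfies $\int_{I_k\times B}g\,d\mu\ge\eta r^2$, and so $\int_{I_k\times B}g^2d\mu\ge\theta r/C$. It follows that $n=O(1/r)$, so the union of these cylinders has $\mu$-measure $O(\tau)$. Integrating $g^2$ over this union we obtain $rn=o(1)$.

The resulting path has duration $(1+C\theta)T+o(1)$. Rescaling time to $[0,T]$ changes its cost by a factor at most $1+C\theta+o(1)$. We let $\tau\to0$, then $\theta\to0$, and then $\delta\to0$. The upper limit of the costs is at most $\int|v|^2+|H|^2d\mu+2|\omega^s|(\T_T)$.

The lengths along these paths are uniformly bounded, and the corrections occupy a fraction $C\theta$ of the time. The $k$-th transport takes place within $O(\tau)$ of $t_k$ and moves the state by $O(\tau)$. Since $u$ is continuous in $L^1$ and $t\mapsto\mu^t(\phi)$ has bounded variation for $\phi\in C^1(\T)$, the paths converge to $(u,\mu)$. Taking the infimum over $(v,\omega)$ completes the proof.\qed

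\section{Proof of Proposition \ref{prop:rec}}\label{sec:rec}
A system is \emph{generic} if it is smooth and has only transversal double points. It is \emph{regular} if in addition it is straight near these points. An \emph{isotopy} is a smooth path of generic systems. It is \emph{rigid} if near each double point the system is a cross of two lines that moves by translation.

We use the following fact. Let $d$ be the signed distance to two lines crossing at the origin, with alternating signs in the four sectors. There are a solution $V:\R^2\to(-1,1)$ of $\Delta V=W'(V)$ and $b\in\R$ such that $V-q(d+b)$ and its derivatives decay exponentially in $|y|$, on each of the four regions between the bisectors. For $W_4$ the existence of such an even solution for every angle is the main result of \cite{KLP}, and the decay is proved in \cite{dPKP}. For $W_{\cos}$ one takes a rotation of
\begin{gather*}
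 V(y)=\frac4\pi\arctan\frac{a_1\cosh(a_2y_2)}{a_2\cosh(a_1y_1)}-1,\qquad a_1^2+a_2^2=1,
\end{gather*}
see \cite{LW}. We fix one solution for each cross.

Let $(u,\Gamma)$ be regular, let $d$ be the signed distance to $\Gamma$, positive where $u=1$, and put $\varrho=\eps^{3/5}$. We define the \emph{diffuse state} $U_\eps$ as follows. In the ball $B_\varrho(x_0)$ around a double point it is $V((x-x_0)/\eps)$. Outside the balls $B_{2\varrho}(x_0)$ it is
\begin{gather*}
 q\Big(\frac d\eps+\sum_{x_0}b\,\chi\big(|x-x_0|/\varrho\big)\Big),
\end{gather*}
where $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$, cut off to $\pm1$ where $|d|\ge\eps^{4/5}$. In between we interpolate with a fixed cutoff at scale $\varrho$. The cutoffs produce errors smaller than any power of $\eps$.

\begin{lemma}\label{lem:rigid}
Along a rigid isotopy the diffuse states converge to the isotopy, and $\D_\eps$ converges to its cost.
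\end{lemma}
\begin{proof}
Away from the double points we have $w_\eps=-q'\Delta d$ and $\partial_tU_\eps=q'\partial_td/\eps$ up to negligible errors, and $\int(q')^2=c_0$. This gives the limit. In $B_{3\varrho}(x_0)$ we have $|w_\eps|\le C\eps\varrho^{-2}e^{-c|d|/\eps}$ up to negligible errors, which contributes $O(\eps^2\varrho^{-3})=O(\eps^{1/5})$. There $U_\eps$ moves by translation, so the energy is $O(\varrho)$ and $\eps\int(\partial_tU_\eps)^2\le C\varrho|\dot x_0|^2$.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let two regular states agree outside $B_\rho(x_0)$. Suppose that in $B_{4\rho}(x_0)\setminus B_\rho(x_0)$ they consist of disjoint polar graphs $\vartheta=\vartheta_i(r)$ with $|r\vartheta_i'|\le1$. Then their diffuse states are joined in time at most $C\rho^2$ by phase fields with
\begin{gather*}
 \limsup_{\eps\to0}\D_\eps\le C\big((\mu_\Gamma+\mu_{\Gamma'})(B_{4\rho}(x_0))+\rho^2\B(\Gamma)+\rho^2\B(\Gamma')\big).
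\end{gather*}
\end{lemma}
\begin{proof}
With a cutoff in $r$, deform each $\vartheta_i$ linearly to the constant $\vartheta_i(2\rho)$ on $[2\rho,3\rho]$. This preserves the order of the arcs. Then shrink the part in $B_{2\rho}(x_0)$ by the factor $\lambda=(1-t/\rho^2)^{2/3}$, prolonging the radial segments. Both motions are rigid isotopies, and their cost has the stated bound.

Stop at $\lambda=\eps^{11/20}$. Since $\varrho\ll\lambda$, the computation in Lemma \ref{lem:rigid} bounds the integrand of $\D_\eps$ in time by $C_\Gamma(\lambda\dot\lambda^2+1/\lambda)$, so dominated convergence applies. Treat the second state in the same way. The two resulting diffuse states differ only on an area $O(\eps^{11/10})$, and they satisfy $\eps^2|\Delta U_\eps|\le C$. Linear interpolation in time $\eps^2$ costs $O(\eps^{1/10})$.
\end{proof}

We call the passage in Lemma \ref{lem:surgery} a \emph{surgery}. It may also be applied to generic states, because these become regular by an isotopy of arbitrarily small cost and duration.

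\begin{proof}[Proof of Proposition \ref{prop:rec}]
We approximate the path by a concatenation of rigid isotopies and surgeries, with arbitrarily small increase of cost and duration. The two lemmas, a rescaling of time and a diagonal argument then give the result. By \eqref{eq:sym} the short surgeries do not affect the convergence. Note that parametrized systems which are close in $W^{2,2}$ are joined by linear interpolation in a short time and at small cost.

\emph{Reconnections.} We treat one point $x_0$ at a time. Straighten the branches through $x_0$ in a small ball $B_{5\rho}(x_0)$, and turn coinciding half-lines slightly apart in the annulus. Then make both systems generic, in the same way outside $B_\rho(x_0)$. These changes are small in $W^{2,2}$, and a surgery of cost $O(\rho)$ performs the reconnection.

\emph{Births and deaths.} Omit the new curve until it has a small length $\rho$, so that its energy is $O(1/\rho)$. Insert a generic approximation of it by a surgery, in a ball that is free of other curves and has distance $O(\rho)$ from its position. Then translate it into place in time $\rho^2$. This costs $O(\rho)$. Deaths are symmetric.

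\emph{Homotopies.} By smoothing and transversality, each remaining part of the path becomes a smooth family that is generic except at finitely many times $t_0$. At $t_0$ there is one simple tangency or one triple point $x_0$. For small $\rho$ the arcs in $B_{5\rho}(x_0)\setminus B_{\rho/2}(x_0)$ are disjoint polar graphs. Let $\sigma\ll\rho^2$ be small. Using a cutoff in the parametrization, pass by an isotopy from $\Gamma_{t_0-\sigma}$ to a system that equals $\Gamma_{t_0-\sigma}$ in $B_{\rho/2}(x_0)$ and $\Gamma_{t_0+\sigma}$ outside $B_\rho(x_0)$. A surgery of cost $O(\rho)$ leads to $\Gamma_{t_0+\sigma}$.

\emph{Isotopies.} Divide the time interval into steps of length $\tau$ and put $\rho=\tau^{3/2}$. During one step, write each branch through a double point $x_0(t)$ as a graph $f$ over the line through $x_0(t)$ that has the initial direction of the branch. In $B_\rho(x_0(t))$ we have $|f'|\le C\tau$. Replace $f$ by $(1-\chi)f$, with a cutoff $\chi$ at scale $\rho$. The isotopy becomes rigid, and its cost per unit time grows by $O(\tau^2/\rho+\rho)$. The steps are connected by $O(1/\tau)$ surgeries of cost $O(\rho)$ and duration $O(\rho^2)$. Both errors are $O(\tau^{1/2})$.
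\end{proof}

\section{Proof of Proposition \ref{prop:static}}\label{sec:static}
Let $W=W_{\cos}$, so that $c_0=8/\pi^2$. We work on the torus $\eps^{-1}\T$ with the variable $y=x/\eps$, and pass to subsequences freely.

\subsection{Regularization and equipartition}
Put $\phi(y)=\pi(1+u_\eps(\eps y))$. Then $\|\Delta\phi-S(\phi)\|_{L^2}^2\le C\eps$, where $S=\sin$ on $[0,2\pi]$ and $S'=1$ elsewhere. Testing with $(\phi-2\pi)_+$ and $\phi_-$ gives the same bound for $\dist(\phi,[0,2\pi])$, and hence for $f_0=\Delta\phi-\sin\phi$.

Let $\Pi$ be the projection onto the frequencies $|\xi|>2$. By contraction in $L^2$ there is $h=\Pi h$ with
\begin{gather*}
 \Delta h=\Pi\big(\sin(\phi+h)-\sin\phi-f_0\big),\qquad\|h\|_{H^2}^2\le C\eps .
\end{gather*}
For $\psi=\phi+h$ the error $f=\Delta\psi-\sin\psi$ has only frequencies $|\xi|\le2$. Therefore
\begin{gather}\label{eq:f}
 \|f\|^2_{H^m}\le C_m\eps\qquad\text{for all }m .
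\end{gather}
By elliptic estimates all derivatives of $\psi$ are uniformly bounded. Every limit of translates of $\psi$ is an entire solution of $\Delta\psi=\sin\psi$ with values in $[0,2\pi]$. We set
\begin{gather*}
 p=2\sin\frac\psi2,\quad e=\frac{p^2+|\nabla\psi|^2}2,\quad P=\frac{p^2-|\nabla\psi|^2}2,\quad\mathsf S=e\,\mathrm{Id}-\nabla\psi\otimes\nabla\psi,
\end{gather*}
and $|\psi|_m=|p|+\sum_{j=1}^m|\nabla^j\psi|$. Replacing $\phi$ by $\psi$ changes energy, discrepancy and stress tensor by $o(1/\eps)$ in $L^1$. In particular the image of $\frac\eps8e\,dy$ on $\T$ converges to $\mu$.

Bounded entire solutions satisfy $P\ge0$ \cite{Mo}. If $P=0$ at a point where $p>0$, the solution is one-dimensional \cite{CGS}. It is then a translate of a \emph{kink} $Q(y\cdot\nu)$, with $Q(t)=4\arctan e^t$ and $|\nu|=1$. We write $\nu=\nabla\psi/|\nabla\psi|$ in general.

\begin{lemma}\label{lem:equi}
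We have $\eps\int|\psi|_m^2\le C_m$, $\ \eps\int|P|\to0$, and
\begin{gather}\label{eq:tail}
 \lim_{\delta\to0}\limsup_{\eps\to0}\ \eps\int_{\{|p|\le\delta\}}|\psi|_m^2=0 .
\end{gather}
\end{lemma}
\begin{proof}
We have $|\psi|_m(y)\le C_m(\|p\|_{L^2(B_1(y))}+\|f\|_{H^m(B_1(y))})$. If the first norm is not small this is trivial. Otherwise $\psi$ is close to one well on $B_{1/2}(y)$, and it is the interior estimate for a linear equation. This gives the first bound.

Let $\Theta(\psi)$ equal $\psi$ below $\delta$ and $\psi-2\pi$ above $2\pi-\delta$, and be affine in between. Then $\Theta\sin\psi\ge0$, $\Theta'\ge-\delta$ and $|\Theta|\le C|p|$. Testing the equation with $\Theta$ gives $\eps\int\Theta\sin\psi\le C\delta+C\eps$. Hence $\eps\int_{\{|p|\le\delta/2\}}p^2\le C\delta+C\eps$. Limits of translates satisfy $|\nabla p|\le p$, so for small $\eps$ the bound $|p(y)|\le\delta$ implies $|p|\le3\delta$ on $B_1(y)$. Together with the pointwise estimate this proves \eqref{eq:tail}.

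For the discrepancy we estimate a determinant, in the spirit of \cite{Se}. We have $\det\mathsf S=eP$ and $\dive\mathsf S=F:=-f\nabla\psi$, with $\|F\|_{L^1}+\|F\|_{L^2}\le C$ and $\|\mathsf S\|_{L^1}+\|\mathsf S\|_{L^2}^2\le C/\eps$. Expand $\int\det\mathsf S$ by Parseval's identity. The zero frequency contributes $O(1)$. For $\xi\ne0$, in an orthonormal frame adapted to $\xi$, the first row of $\hat{\mathsf S}(\xi)$ has modulus $|\hat F(\xi)|/|\xi|$. Thus
\begin{gather*}
 \Big|\int eP\Big|\le C+C\|\mathsf S\|_{L^2}\|F\|_{\dot H^{-1}}\le C\eps^{-1/2}|\log\eps|^{1/2}.
\end{gather*}
Since $P\ge-o(1)$ uniformly, $\eps\int e|P|\to0$. Now \eqref{eq:tail} gives $\eps\int|P|\to0$.
\end{proof}

This proves the first claim of the proposition. It also shows that at all points of $\{p\ge\delta\}$, outside a set of measure $o(1/\eps)$, the function $\psi$ is close to a kink in every $C^m_{\rm loc}$.

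Let $\Psi$ be a continuous function of $(\psi,\dots,\nabla^m\psi)$ with $|\Psi|\le C|\psi|_m^2$. We denote by $\langle\Psi\rangle(\nu)$ its integral across the kink with normal $\nu$. For example $\langle e\rangle=8$.

\begin{lemma}\label{lem:aver}
There is a finite measure $V$ on $\T\times S^1$, with projection $\mu$ on $\T$, such that for all such $\Psi$ and all $\eta\in C(\T)$
\begin{gather*}
 \eps\int\eta(\eps y)\Psi\,dy\to\int\eta\,\langle\Psi\rangle\,dV .
\end{gather*}
\end{lemma}
\begin{proof}
Fix $k_0\in C_c^\infty(0,2\pi)$, $k_0\ge0$, with $\langle k_0\rangle=1$. Let $V$ be the limit of the images of $\eps k_0(\psi)\,dy$ under $y\mapsto(\eps y,\nu)$. By \eqref{eq:tail} and the closeness to kinks it suffices to consider smooth $\eta$ and $\Psi=k(\psi,\nu)$, with $k$ smooth and compactly supported in $(0,2\pi)\times S^1$. Subtracting $\langle k\rangle k_0$ we may assume $\langle k\rangle=0$. Then $k(Q,\nu)=\frac d{dt}K(Q,\nu)$ with $K$ of the same type. Extend $K$ smoothly in its second variable to $\R^2$. The divergence of $K(\psi,\nabla\psi/p)\nabla\psi/p$ equals $k$ on kinks, so it differs from $k(\psi,\nu)$ by $o(1/\eps)$ in $L^1$. An integration by parts shows that the limit is zero. The choice $\Psi=e$ identifies the projection.
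\end{proof}

\subsection{The lifted current}
We identify $\R^2$ with $\mathbb C$ and write $\nu=e^{i\alpha}$ and $\mathsf t=i\nu$. By \eqref{eq:f} and the compactness of measure-function pairs \cite{Hu}, there is $\kappa\in L^2(V)$ such that the images of $\frac18f|\nabla\psi|\,dy$ converge to $\kappa V$.

Let $k$ be odd. Test the conservation law \eqref{eq:law} of the Appendix with $\eta(\eps y)$. The term $\mathsf r_k$ contributes $O(\eps)$. By Lemma \ref{lem:aver} and \eqref{eq:values}, $\mathsf a_k-\bar\nu^k|\nabla\psi|$ is $o(\eps^{-1/2})$ in $L^2$. So the right-hand side converges to $8\int\eta\bar\nu^k\kappa\,dV$. The left-hand side converges to
\begin{gather*}
 -\frac4k\int\bar\nu^{k+1}\bar D\eta-\bar\nu^{k-1}D\eta\,dV=-\frac{8i}k\int\bar\nu^k\,\mathsf t\cdot\nabla\eta\,dV .
\end{gather*}
Let $\iota(x,\nu)=(x,-\nu)$. Taking complex conjugates and Fourier series in $\alpha$, we conclude that
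\begin{gather*}
 \int\mathsf t\cdot\nabla_x\eta+\kappa\,\partial_\alpha\eta\,dV=0\qquad\text{for all smooth }\eta\text{ with }\eta\circ\iota=-\eta .
\end{gather*}
So the $1$-current $\cT=(\mathsf t,\kappa)V-\iota_\#\big((\mathsf t,\kappa)V\big)$ on $\T\times S^1$ has no boundary. It has the form $(\mathsf t,\tilde\kappa)\tilde V$ with $\tilde V=V+\iota_\#V$ and $\tilde\kappa\in L^2(\tilde V)$.

\begin{lemma}\label{lem:slice}
For almost every $s$ the slice $\cT_s$ of $\cT$ by $\{x_1=s\}$ is a finite sum of Dirac masses with integer coefficients. The function $u(s,\cdot)$ jumps exactly at the points over which the positive part of $\cT_s$ has odd mass. The same holds for $x_2$.
\end{lemma}
\begin{proof}
Let $\ell_s=\{y_1=s/\eps\}$ and $F_\eps(s)=\int_{\ell_s}\eta(\eps y)(\rho_{k+1}-\sigma_{k-1})\,dy_2$. By \eqref{eq:law}, $F_\eps$ is the sum of a function bounded in $BV$ and one that tends to zero in $L^1$. Hence it converges in $L^1(ds)$. By Lemma \ref{lem:aver} its limit is $\frac{4i}k\cT_s(\eta\bar\nu^k)$.

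Fix $\delta$ and $\Lambda$. Outside a set of $s$ of measure $C/\Lambda+o(1)$ we have $\int_{\ell_s}e\le\Lambda$ and $\int_{\ell_s}|P|=o(1)$. On these lines $P\to0$ uniformly, so $\psi$ is close to a kink near each point with $p\ge\delta$. A kink contributes $8/|\nu_2|$ to $\int_{\ell_s}e$. Hence $\ell_s\cap\{p\ge\delta\}$ consists of at most $\Lambda$ intervals. Each contains exactly one point of $Y_s=\ell_s\cap\{\psi=\pi\}$, and there $|\nu_2|\ge1/\Lambda$.

By \eqref{eq:values} a kink contributes $\frac{8i}k\eta\bar\nu^k\sign\mathsf t_1$ to $F_\eps(s)$. By \eqref{eq:tail} the contribution of $\{p<\delta\}$ is small in $L^1(ds)$. Letting $\delta\to0$ and $\Lambda\to\infty$, we see that
\begin{gather*}
 \sum_{y\in Y_s}\sign\mathsf t_1\,\big(\delta_{(\eps y,\nu)}-\delta_{(\eps y,-\nu)}\big),
\end{gather*}
tested with any $\eta\bar\nu^k$, converges in measure with respect to $s$ to the corresponding value of $\cT_s$.

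For almost every $s$ we can therefore select a subsequence along which these sums converge weakly to $\cT_s$, the number of points and $1/|\nu_2|$ stay bounded, and $u_\eps(s,\cdot)\to u(s,\cdot)$. The positive atoms have $\mathsf t_1>0$ and the negative ones $\mathsf t_1<0$, uniformly, so they do not cancel. Since $\psi-\pi$ changes sign exactly on $Y_s$, both claims follow.
\end{proof}

If the slices of a normal $1$-current by a function $x_j$ are atomic, then its restriction to $dx_j$ is concentrated on a countably rectifiable set \cite[Section 7]{AK}. As $|\mathsf t|=1$, this holds for $\cT$ itself. So $\cT$ is rectifiable, and by Lemma \ref{lem:slice} it is an integral cycle.

Choose $\alpha_0$ such that $\tilde V$ does not charge $\{\alpha=\alpha_0\}$ and the restriction $\cT^+$ of $\cT$ to $\{\alpha_0<\alpha<\alpha_0+\pi\}$ is an integral current. By \cite[4.2.25]{Fe}, $\cT^+$ is a sum of finitely many Lipschitz arcs and countably many closed curves, without cancellation of mass or of boundary. Their projections to $\T$ are $W^{2,2}$ curves with unit tangent $\mathsf t$ and curvature $\tilde\kappa$. Since $\tilde\kappa\in L^2(\tilde V)$, only finitely many are closed.

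We have $\cT=\cT^+-\iota_\#\cT^+$, hence $\partial\cT^+=\iota_\#\partial\cT^+$. So the ends of the projected arcs can be grouped in pairs with the same position and opposite outward tangents. Gluing them gives a system $\Gamma$ whose varifold is $V$, up to the sign of $\nu$. Thus $\mu=\mu_\Gamma$. By Lemma \ref{lem:slice} and the slicing of $BV$ functions, $(u,\Gamma)$ is a state.

Finally, $c_0^{-1}w_\eps\nabla u_\eps$ is the divergence of the normalized stress tensor of $u_\eps$. By Lemma \ref{lem:aver} this tensor converges to $\mathsf t\otimes\mathsf t\,\mu_\Gamma$, whose divergence is $H\mu_\Gamma$. The measures $w_\eps\nabla u_\eps$ are bounded, so they converge weakly.\qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:brakke}}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) We follow \cite{MR}. We may assume that $\A_\eps(u_\eps)$ converges to a finite limit. By \eqref{eq:sym} the energies and $\D_\eps$ are bounded. We have
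\begin{gather*}
 \partial_t\mu_\eps^t+\dive j_\eps=\omega_\eps,\qquad j_\eps=-c_0^{-1}\eps\,\partial_tu_\eps\nabla u_\eps,\qquad\omega_\eps=c_0^{-1}w_\eps\partial_tu_\eps .
\end{gather*}
So $t\mapsto\mu_\eps^t(\phi)$ is bounded in $BV$ for $\phi\in C^1(\T)$. Along a subsequence $\mu_\eps^t\to\mu^t$ and $u_\eps(t)\to u(t)$ for almost all $t$. Also $\omega_\eps\to\omega$ and $c_0^{-1}(\eps(\partial_tu_\eps)^2+w_\eps^2/\eps)\to\beta$ as measures on $\T_T$.

By Fatou's lemma Proposition \ref{prop:static} applies at almost every time, along a further subsequence depending on that time. Hence almost every slice is a state, and $H\in L^2(\mu)$ by Cauchy--Schwarz and Fatou's lemma.

The times at which $\int w_\eps^2/\eps>k$ have measure at most $C/k$. They contribute $O(k^{-1/2})$ to the integrals of $|w_\eps\nabla u_\eps|$ and of $|H|\mu$. On the other times we use Proposition \ref{prop:static} and dominated convergence. Letting $k\to\infty$ we obtain on $\T_T$
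\begin{gather*}
 c_0^{-1}\eps|\nabla u_\eps|^2\to\mu,\qquad 2c_0^{-1}W(u_\eps)/\eps\to\mu,\qquad c_0^{-1}w_\eps\nabla u_\eps\to H\mu .
\end{gather*}
By the compactness of measure-function pairs \cite{Hu}, $j_\eps\to v\mu$ with $v\in L^2(\mu)$, and \eqref{eq:cont} holds. In the same way $\sqrt{2W(u_\eps)}\,|\partial_tu_\eps|$ converges to a measure with an $L^2(\mu)$ density, which gives Definition \ref{def:flow}(b). So $(u,\mu)$ is an immersed flow.

Lower semicontinuity for the pairs $c_0^{-1}(\eps\partial_tu_\eps\pm w_\eps)\nabla u_\eps\to-(v\mp H)\mu$ yields
\begin{gather}\label{eq:pm}
 \beta\pm2\omega\ge|v\mp H|^2\mu .
\end{gather}
Hence $\beta\ge(|v|^2+|H|^2)\mu$ and $\beta\ge2|\omega|$. Separating the absolutely continuous and singular parts, we get
\begin{gather}\label{eq:beta}
 \beta\ge(|v|^2+|H|^2)\mu+2|\omega^s| .
\end{gather}
Since $\D_\eps(u_\eps)\to\beta(\T_T)$, the claim follows from \eqref{eq:sym}.

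(ii) Theorem \ref{thm:dense}, Proposition \ref{prop:rec} and a diagonal argument give $u_\eps\to(u,\mu)$ with the stated end values and $\limsup\D_\eps(u_\eps)\le\D(u,\mu)$. By (i) and \eqref{eq:sym}, $\A_\eps(u_\eps)\to\A(u,\mu)$.

Apply the proof of (i) to this sequence. The resulting pair $(v,\omega)$ is minimizing, and equality holds in \eqref{eq:beta}. The two inequalities \eqref{eq:pm} then force $\omega-\omega^s=-(v\cdot H)\mu$. Since $\mu^T(\T)-\mu^0(\T)=\omega(\T_T)$, this gives \eqref{eq:formula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brakke}]
Necessity follows from Theorem \ref{thm:main}(i). Conversely, if almost every slice is a state, then $(u,\mu)$ is an immersed flow. The initial system has bounded density ratios, and Huisken's monotonicity formula \cite{Il} gives \eqref{eq:density}. Since $\omega\le-|H|^2\mu$,
\begin{gather*}
 \D(u,\mu)\le2\int|H|^2d\mu+2|\omega^s|(\T_T)\le-2\omega(\T_T)=2\mu^0(\T)-2\mu^T(\T).
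\end{gather*}
So $\A(u,\mu)\le0$, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

\section{Conclusions}\label{sec:concl}
\subsection{Comparison with the relaxed reduced action}
Consider the switching problem $u_\eps(0)=-1$, $u_\eps(T)=1$, with the topology of $L^1(\T_T)$. As in \cite{MR}, let $\overline\A$ be the lower semicontinuous envelope of $\A^0$ over piecewise smooth evolutions of embedded curves.

\begin{proposition}
For both potentials there is $u$ such that $\overline\A(u)=\infty$, although $u$ is the limit of switching paths with bounded action. In particular $\A_\eps$ does not Gamma-converge to $\overline\A$.
\end{proposition}
\begin{proof}
Grow a smooth figure-eight curve from a point by dilation, keep it at rest during a time interval $I$, and shrink it again. Then nucleate a double closed geodesic, move its two copies in opposite directions around the torus, and let them annihilate. This is an immersed flow from $-1$ to $1$ with bounded density ratios. Theorem \ref{thm:main} provides the switching paths.

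Suppose that $u_k\to u$ with $\A^0(u_k)\le C$. Expanding the square in \eqref{eq:red} bounds the lengths of the interfaces and the time integrals of $\B$. By Fatou's lemma there is $t\in I$ such that a subsequence of the embedded interfaces converges in $C^1$ to a system bounding $u(t)$. This system contains the figure-eight, so two of its branches cross transversally. Such a crossing persists under small $C^1$ perturbations, which is a contradiction.
\end{proof}

The approximation of limit evolutions by piecewise smooth ones, assumed in \cite{MR}, thus fails for embedded curves. Theorem \ref{thm:dense} shows that it holds for immersed curves, under \eqref{eq:density}.

\subsection{What remains open}
For $W_{\cos}$ and the switching problem, Theorem \ref{thm:main} and the usual compactness give, in $L^1(\T_T)$,
\begin{gather*}
 \inf_\mu\A(u,\mu)\le\Gamma\text{-}\liminf_{\eps\to0}\A_\eps(u)\le\Gamma\text{-}\limsup_{\eps\to0}\A_\eps(u)\le\inf_{\mu\text{ with }\eqref{eq:density}}\A(u,\mu),
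\end{gather*}
where $\mu^0=\mu^T=0$. We do not know whether the two infima always agree. Finite action does not imply \eqref{eq:density}, and the constants in Lemma \ref{lem:crude} depend on $N$. For $W_4$ our theorem makes no statement about limits whose slices are not systems of curves. Nothing is claimed in dimensions $n\ge3$.

\appendix
\section{Conservation laws}
We use the classical generating series of the B\"acklund transformation \cite{WSK}, keeping track of the error $f=\Delta\psi-\sin\psi$. Let $D=\partial_1-i\partial_2$ and $\bar D=\partial_1+i\partial_2$. Define formal power series $\mathsf g,\mathsf R,\mathsf A$ in $\lambda$, without constant terms, recursively by
\begin{gather*}
 \sin\mathsf g=\lambda(D\mathsf g-D\psi),\qquad(\cos\mathsf g-\lambda D)\mathsf R=-\lambda f,\qquad(\cos\mathsf g+\lambda D)\mathsf A=-\lambda\sin\mathsf g .
\end{gather*}
Applying $\bar D$ to the first equation shows that $\bar D\mathsf g-\lambda\sin(\mathsf g-\psi)$ solves the second, so it equals $\mathsf R$. For $\rho=1-\cos\mathsf g$ and $\sigma=1-\cos(\mathsf g-\psi)$ we then find
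\begin{gather*}
 \bar D\rho-\lambda^2D\sigma=\mathsf R\sin\mathsf g=f\mathsf A-D(\mathsf A\mathsf R).
\end{gather*}
Let $\rho_j,\sigma_j$ be the coefficients of $\lambda^j$ in $\rho,\sigma$. Let $\mathsf a_k$ and $\mathsf r_k$ be the coefficients of $\lambda^{k+1}$ in $\mathsf A$ and $\mathsf A\mathsf R$. Then
\begin{gather}\label{eq:law}
 \bar D\rho_{k+1}-D(\sigma_{k-1}-\mathsf r_k)=f\,\mathsf a_k .
\end{gather}
The coefficients of $\mathsf g$ are polynomials without constant term in the derivatives of $\psi$. When these derivatives are bounded we therefore have, for some $m=m(k)$,
\begin{gather*}
 |\rho_{k+1}|+|\sigma_{k-1}|\le C|\psi|_m^2,\qquad|\mathsf a_k|\le C|\psi|_m,\qquad|\mathsf r_k|\le C|\psi|_m\sum_{j\le m}|\nabla^jf| .
\end{gather*}
On the kink $\psi=Q(t)$, $t=y\cdot\nu$, we have $D=\bar\nu\,\partial_t$ and $Q'=2\sech t$. With $\zeta=\lambda\bar\nu$, substitution shows that
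\begin{gather*}
 \tan\frac{\mathsf g}2=\frac{-\zeta\sech t}{1+\zeta\tanh t},\qquad
 \rho=\zeta^2\sigma=\frac{2\zeta^2\sech^2t}{1+2\zeta\tanh t+\zeta^2},\qquad
 \mathsf A=\frac{\lambda\zeta}{1-\zeta^2}\,Q' .
\end{gather*}
Since $\int\rho\,dt=2\zeta\log\frac{1+\zeta}{1-\zeta}$, we obtain for odd $k$
\begin{gather}\label{eq:values}
 \langle\rho_{k+1}\rangle=\frac4k\bar\nu^{k+1},\qquad\langle\sigma_{k-1}\rangle=\frac4k\bar\nu^{k-1},\qquad\mathsf a_k=\bar\nu^kQ' .
\end{gather}

\end{document}
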